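\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\p}{\partial}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\lec}{\lesssim}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\LR}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Scattering for the energy-critical Boussinesq equation]{Scattering for the defocusing energy-critical Boussinesq equation and for NLS without gauge invariance}
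\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the defocusing energy-critical Boussinesq equation
\[
\p_t^2w-\Delta w+\Delta^2w=\Delta\big(|w|^{\frac{4}{d-2}}w\big),\qquad (t,x)\in\R\times\R^d .
\]
We show that finite-energy solutions of any size are global and scatter when $d\ge5$. The same holds for radial solutions when $d=3,4$. At high frequencies the equation becomes an energy-critical NLS that does not conserve mass. We prove global spacetime bounds for such equations, with a general nonnegative homogeneous potential, under the same assumptions on dimension and symmetry. Self-similar concentration, which is usually ruled out by mass conservation, is excluded by a Carleman inequality.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Introduction}
Throughout the paper $d\ge3$ and $p=\frac{d+2}{d-2}$. We study the generalized ``good'' Boussinesq equation
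\begin{equation}\label{B}
\begin{cases}
\p_t^2w-\Delta w+\Delta^2w=\Delta(|w|^{p-1}w),\qquad (t,x)\in\R\times\R^d,\\
(w,\p_tw)|_{t=0}=(w_0,w_1)\in H^1(\R^d)\times\dot H^{-1}(\R^d),
\end{cases}
\end{equation}
for real-valued $w$. Equations of this form arise as models for long waves and nonlinear strings. The conserved energy is
\[
\E(w)=\frac12\|\p_tw\|_{\dot H^{-1}}^2+\frac12\|w\|_{H^1}^2+\frac1{p+1}\|w\|_{L^{p+1}}^{p+1},
\]
and $p+1$ is the critical Sobolev exponent. The function $\psi=w+i(-\Delta)^{-1}\p_tw$ satisfies
\begin{equation}\label{psi}
i\p_t\psi+\Delta\psi=\Re\psi+|\Re\psi|^{p-1}\Re\psi .
\end{equation}
The term $\Re\psi$ is negligible at small scales. This leads to the class of equations
\begin{equation}\label{NLS}
i\p_tu+\Delta u=f(u),\qquad u(0)=u_0\in\dot H^1(\R^d),\qquad f=\p_{\Re z}F+i\p_{\Im z}F .
\end{equation}
We assume that $F\in C^2(\C;\R)$ and that, for $z,\zeta\in\C$ and $\la>0$,
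\begin{equation}\label{F}
\begin{gathered}
F(z)\ge0,\qquad F(\la z)=\la^{p+1}F(z),\\
|Df(z)-Df(\zeta)|\lec|z-\zeta|^\alpha(|z|+|\zeta|)^{p-1-\alpha},\qquad \alpha:=\min\{1,p-1\}.
\end{gathered}
\end{equation}
Equation \eqref{B} corresponds to $F(z)=\frac1{p+1}|\Re z|^{p+1}$. The energy of \eqref{NLS},
\[
E(u)=\int_{\R^d}\Big(\frac12|\nabla u|^2+F(u)\Big)dx,
\]
is conserved. It is invariant under the scaling $u\mapsto\la^{\frac{d-2}2}u(\la^2t,\la x)$, which preserves the equation. We do not assume the gauge invariance $F(e^{i\theta}z)=F(z)$. Without it the mass is not conserved, and there is no Galilean symmetry.

\subsection{Known results}
For the Cauchy problem and small solutions of generalized Boussinesq equations, see \cite{BS,Lin,Liu,CO,MPP}. Recent results on focusing dynamics are in \cite{LWZ}. The work closest to ours is that of Chen, Guo, and Shao \cite{CGS}. They developed the local and small-data theory in the energy space. They also proved scattering for large radial data in the defocusing case, for $d\ge3$ and powers in $[1+\frac4d,\frac{d+2}{d-2})$. To our knowledge, at the critical power even global existence was unknown for large data, radial or not.

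For \eqref{NLS} with $f(u)=|u|^{p-1}u$, global spacetime bounds are due to Bourgain \cite{Bo} and Tao \cite{T05} in the radial case. The general case is due to Colliander, Keel, Staffilani, Takaoka, and Tao \cite{CKSTT}, Ryckman and Visan \cite{RV}, and Visan \cite{V}. The focusing equation below the ground state was treated by Kenig and Merle \cite{KM} and Killip and Visan \cite{KV}. These results yield global existence for lower-order perturbations of the equation \cite{TVZ,KOPV}. They do not apply to \eqref{psi}, where gauge invariance is broken by the critical term itself. Wang's recent theorem on general mass-critical Hamiltonian systems \cite{W} also assumes gauge invariance.

\subsection{Main results}
Set $S_I(u):=\int_I\int_{\R^d}|u|^{2p}\,dx\,dt$.

\begin{defn}
(i) A \emph{solution} of \eqref{NLS} on an interval $I$ is a function $u\in C(I;\dot H^1)$ that satisfies the Duhamel formula and has $S_J(u)<\infty$ for compact $J\subset I$. Solutions of \eqref{B} are defined in the same way, with $(w,\p_tw)\in C(I;H^1\times\dot H^{-1})$.

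(ii) A global solution \emph{scatters} forward (backward) if its distance to some solution of the corresponding linear equation tends to $0$ as $t\to+\infty$ ($t\to-\infty$). The distance is taken in $\dot H^1$ for \eqref{NLS} and in $H^1\times\dot H^{-1}$ for \eqref{B}.
\end{defn}

\begin{thm}\label{thm:B}
Let $(w_0,w_1)\in H^1\times\dot H^{-1}$. Assume that $d\ge5$, or that $d\in\{3,4\}$ and the data are radial. Then \eqref{B} has a unique global solution. It satisfies $S_\R(w)<\infty$ and scatters in both time directions.
\end{thm}

The main step toward Theorem \ref{thm:B} is the following.

\begin{thm}\label{thm:N}
Let $F$ satisfy \eqref{F} and let $u_0\in\dot H^1$. Assume that $d\ge5$, or that $d\in\{3,4\}$ and $u_0$ is radial. Then \eqref{NLS} has a unique global solution. It satisfies $S_\R(u)\le C(E(u_0))$ and scatters in both time directions.
\end{thm}

\begin{rem}
We do not settle the non-radial problem for $d=3,4$. The assumption $d\ge5$ is needed only in Section \ref{sec:nonrad}.
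\end{rem}

From now on, all solutions are understood to be radial when $d\in\{3,4\}$, and spatial translations are then omitted.

\subsection{Idea of proof}
We prove Theorem \ref{thm:N} by the concentration-compactness method of \cite{KM,KTV,KV}. A counterexample gives an almost periodic solution with a length scale $\la(t)$. We may arrange that either $\la(t)\sim\sqrt t$ on $(0,\infty)$ or $\la(t)\le1$.

In the first scenario $\|u(t)\|_{L^2}\lec\sqrt t$. For a gauge invariant equation this contradicts mass conservation at once. For \eqref{NLS} it is consistent with the energy, momentum and virial identities, so we use unique continuation instead. The use of unique continuation in a critical problem goes back to Escauriaza, Seregin, and \v Sver\'ak \cite{ESS}. Our tool is a Carleman inequality of Ionescu and Kenig \cite{IK}. It does not apply directly to $u$, whose mass grows as $t\to\infty$. We extend $u$ by zero to $t\le0$ and consider the difference $u(t+1)-u(t)$. This function vanishes at $t=-1$ and tends to $0$ in $L^2$ as $t\to\infty$. By local smoothing it also has a finite global endpoint Strichartz norm. After a pseudo-conformal transformation, the Carleman inequality forces it to vanish.

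In the second scenario we adapt the negative regularity argument of \cite{KV} to show that $u\in L^\infty_tL^2_x$. Without Galilean symmetry we cannot normalize the momentum to zero. We therefore use a Morawetz weight depending only on the directions orthogonal to the momentum. This device is borrowed from Pausader's work on the beam equation \cite{Pa}.

Global existence for \eqref{B} then follows by perturbation on short time intervals, as in \cite{TVZ}. For scattering we combine a criterion in the spirit of Tao \cite{T04,T07} with a Lin--Strauss estimate \cite{LS}. As in Nakanishi \cite{Na}, the contradiction is a logarithmic divergence in that estimate.

{\bf Organization of this paper.}
Section 2 contains the local theory and some basic estimates. Section 3 reduces Theorem \ref{thm:N} to the two scenarios, which are excluded in Sections 4 and 5. Theorem \ref{thm:B} is proved in Section 6.

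\section{Preliminaries}

We write $\|\cdot\|_q$ for the $L^q(\R^d)$ norm, and $2^*=p+1$, $2_*=\frac{2d}{d+2}$. The Littlewood--Paley pieces of $u$ are $u_N=P_Nu$ and $u_{\le N}$, $N\in2^\Z$. Put
\[
X(I):=L^\infty_tL^2_x\cap L^2_tL^{2^*}_x(I\times\R^d),\qquad
\|u\|_{W(I)}:=\|\nabla u\|_{L^{2p}_tL^{\kappa}_x(I\times\R^d)},\quad\kappa=\tfrac{2d(d+2)}{d^2+4}.
\]
The Strichartz estimates \cite{KT} bound the $X$ norm of a solution by its data in $L^2$ and its source in $L^1_tL^2_x+L^2_tL^{2_*}_x$. The Sobolev and H\"older inequalities give
\begin{equation}\label{holder}
\|u\|_{L^{2p}_{t,x}}\lec\|u\|_W\lec\|\nabla u\|_X,\qquad
\big\||a|^{p-1}\nabla b\big\|_{L^2_tL^{2_*}_x}\le\|a\|_{L^{2p}_{t,x}}^{p-1}\|b\|_W .
\end{equation}
We also use the refined Sobolev inequality \cite{GMO}
\begin{equation}\label{GMO}
\|h\|_{2^*}\lec\|\nabla h\|_2^{1-\frac2d}\Big(\sup_NN^{-\frac{d-2}2}\|h_N\|_\infty\Big)^{\frac2d}.
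\end{equation}

Let $H=\sqrt{\Delta^2-\Delta}$ and $U=-\Delta H^{-1}$. In terms of $v=w+iH^{-1}\p_tw$, equation \eqref{B} reads
\begin{equation}\label{v}
i\p_tv-Hv=Uf(v),\qquad \E=\tfrac12\|v\|_{H^1}^2+\int F(v)\,dx,
\end{equation}
where $F(z)=\frac1{p+1}|\Re z|^{p+1}$. The operator $U$ is bounded on $L^q$ for $1<q<\infty$. By Gustafson, Nakanishi, and Tsai \cite[Theorem 2.1]{GNT}, $e^{-itH}$ satisfies the same Strichartz estimates as $e^{it\Delta}$. It also satisfies the same dispersive estimate, with norm $\lec|t|^{-(\frac d2-\frac dq)}$ from $L^{q'}$ to $L^q$ for $2\le q<\infty$.

\subsection{Local well-posedness and stability}
The standard local theory \cite{CW,TV} requires neither gauge invariance nor a sign condition. For \eqref{v} it uses only the estimates just recalled; see also \cite{CGS}.

\begin{prop}\label{prop:lwp}
Equations \eqref{NLS} and \eqref{v} have unique maximal solutions for data in $\dot H^1$ and $H^1$, respectively, and the energy is conserved. Bounds on $S_J$ and on the energy give a bound on $\|\nabla u\|_{X(J)}$, respectively $\|\LR\nabla v\|_{X(J)}$. If $S_{[t_0,\sup I)}$ is finite, then $\sup I=\infty$ and the solution scatters forward; the same holds backward. For every $\phi\in\dot H^1$ and each sign, there is a solution of \eqref{NLS} near $t=\pm\infty$ that is asymptotic to $e^{it\Delta}\phi$.
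\end{prop}

The next result is the long-time perturbation theorem of Tao and Visan \cite{TV}. Their assumptions on $f$ follow from \eqref{F}.

\begin{thm}[Stability]\label{thm:stab}
Given $A,\eta>0$, there is $\e>0$ with the following property. Suppose that $(i\p_t+\Delta)\tilde u=f(\tilde u)+e$ on a compact interval $I\ni t_0$, and that
\[
\|\nabla\tilde u\|_{L^\infty_tL^2_x}+S_I(\tilde u)\le A,\qquad
\|\nabla(u_0-\tilde u(t_0))\|_2+\|\nabla e\|_{L^2_tL^{2_*}_x}\le\e .
\]
Then the solution of \eqref{NLS} with $u(t_0)=u_0$ exists on $I$, and $\|\nabla(u-\tilde u)\|_{X(I)}\le\eta$.
\end{thm}

\subsection{Local smoothing and the momentum identity}

\begin{lem}\label{lem:smooth}
Let $u$ solve \eqref{NLS} on $J=[t_0,t_0+2]$ with $\|\nabla u\|_{X(J)}\le A$, and let $\chi\in C_c^\infty(\R^d)$. Then
\begin{gather}
\|\chi u\|_{L^2(J;H^{3/2})}+\|\p_t(\chi u)\|_{L^2(J;H^{-1/2})}\lec_{A,\chi}1,\label{smooth1}\\
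\|\chi(u(\cdot+\sigma)-u)\|_{L^2([t_0,t_0+1]\times\R^d)}\lec_{A,\chi}\sigma^{3/4},\qquad0<\sigma\le1.\label{smooth2}
\end{gather}
\end{lem}

\begin{proof}
By H\"older's inequality, $\nabla f(u)$ is bounded in the dual Strichartz space $L^{2(d+2)/(d+4)}_{t,x}$, whose exponent is less than $2$. Apply the local smoothing estimate $\|\chi e^{it\Delta}h\|_{L^2(J;H^{1/2})}\lec\|h\|_2$ \cite{CS} and the Christ--Kiselev lemma \cite{CK} to $\nabla u$. This bounds the first term in \eqref{smooth1}. The second is bounded by the equation, since $\|f(u)\|_{L^2_{t,x}}^2\lec S_J(u)$.

For \eqref{smooth2}, split $\chi u$ at frequency $K$. The high part contributes $K^{-3/2}$ and the low part contributes $\sigma K^{1/2}$. Take $K=\sigma^{-1/2}$.
\end{proof}

For a smooth real vector field $Y$ with compact support, put $Z_Y(t):=2\Im\int\bar u\,Y\cdot\nabla u\,dx$. Solutions of \eqref{NLS} satisfy
\begin{equation}\label{mom}
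Z_Y'=\int\Big(4\,\p_kY_j\Re(\p_j\bar u\,\p_ku)-(\Delta\dv Y)|u|^2+2(p-1)(\dv Y)F(u)\Big)dx .
\end{equation}
Indeed, the nonlinearity contributes $2\Re(\bar f\,\nabla u-\bar u\,\nabla f)$ to $\p_t(2\Im\bar u\nabla u)$. This equals $-2(p-1)\nabla F(u)$, because $\Re(\bar f\nabla u)=\nabla F(u)$ and $\Re(\bar uf)=(p+1)F(u)$. The computation is justified by mollification, as $f(u)\in L^2_{t,x}$ locally in time.

A potential homogeneous of degree $2$ contributes nothing, so \eqref{mom} also holds for solutions $\psi$ of \eqref{psi}. If $u\in C(I;H^1)$, we may take any $Y$ that is bounded together with its derivatives.

\subsection{A nonlinear estimate}
We fix a small $\de>0$ and define $r>2^*$ by $\frac dr=\frac{d-2}2-\de$. We take $\de$ so small that
\[
r<\infty,\qquad\theta:=\frac{1-p\de}{1+\de}>0,\qquad c_0:=\theta+p-2>0,\qquad\ell:=pr'\in(2,2^*).
\]
Both linear groups map $L^{r'}$ to $L^r$ with norm $\lec|t|^{-1-\de}$. With Bernstein's inequality, this gives
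\begin{equation}\label{kernel}
\int_\R\|e^{is\Delta}P_Ng(s)\|_r\,ds\lec\int_\R\min\{N^{2+2\de},|s|^{-1-\de}\}\,ds\ \sup_s\|P_Ng(s)\|_{r'}\lec N^{2\de}\sup_s\|P_Ng(s)\|_{r'},
\end{equation}
and likewise for $e^{-isH}U$. Define
\[
a_h(N):=\sup_{M\le N}M^{-\de}\|h_M\|_r .
\]
Bernstein's inequality shows that $a_h(N)\lec\|h\|_{2^*}$. The next lemma is a variant of an estimate in \cite{KV}.

\begin{lem}\label{lem:K}
If $\|\nabla h\|_2\le A$, then
\[
N^\de\|P_Nf(h)\|_{r'}\lec_A\sum_{M\ge N}\Big(\frac NM\Big)^\de a_h(M)^{1+c_0}.
\]
\end{lem}

\begin{proof}
Define $q$ by $\frac1q=\frac1{r'}-\frac{p-1}r$, which equals $\frac{1-\theta}2+\frac\theta r$. Then
\[
\|h_{\le M}\|_r\lec M^\de a_h(M),\qquad
\|h_M\|_q\lec_AM^{-(1-\theta)+\theta\de}a_h(M)^\theta=M^{-p\de}a_h(M)^\theta .
\]
Hence $\|f(h_{\le M})-f(h_{\le M/2})\|_{r'}\lec M^{-\de}a_h(M)^{1+c_0}$. Since $p\de<1$, we also have
\[
\|P_Nf(h_{\le N})\|_{r'}\lec N^{-1}\|\nabla h_{\le N}\|_q\|h_{\le N}\|_r^{p-1}\lec N^{-\de}a_h(N)^{1+c_0}.
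\]
Now sum the series $f(h)=f(h_{\le N})+\sum_{M>N}\big(f(h_{\le M})-f(h_{\le M/2})\big)$.
\end{proof}

\begin{lem}\label{lem:small}
Given $A$, there is $\eta>0$ with the following property. Let $u$ solve \eqref{NLS} on $[T,T')$ with $E(u)\le A$, and assume
\[
\sup_{\tau\ge0}\|e^{i\tau\Delta}u(T)\|_{2^*}\le\eta .
\]
Then $\|\nabla u\|_{X([T,T'))}\lec_A1$. The same holds for \eqref{v}, with $e^{-i\tau H}$ in place of $e^{i\tau\Delta}$, and backward in time.
\end{lem}

\begin{proof}
The function $b(t):=\sup_{T\le s\le t}\sup_Na_{u(s)}(N)$ is continuous, and $b(T)\lec\eta$. The Duhamel formula, \eqref{kernel}, and Lemma \ref{lem:K} give $b(t)\lec_A\eta+b(t)^{1+c_0}$. Thus $b\lec_A\eta$ if $\eta$ is small. By Bernstein's inequality and \eqref{GMO}, $\sup_t\|u(t)\|_{2^*}\lec_A\eta^{2/d}$. On compact subintervals we have
\[
\|\nabla u\|_X\lec_A1+\|u\|_{L^\infty_tL^{2^*}_x}^{p-1}\|\nabla u\|_{L^2_tL^{2^*}_x},
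\]
and the last term can be absorbed.
\end{proof}

\section{Minimal energy blow-up solution}

Let $L(E)$ be the supremum of $S_J(u)$ over all solutions of \eqref{NLS} on compact intervals $J$ with $E(u)\le E$. Put $E_c:=\sup\{E:L(E)<\infty\}$. Lemma \ref{lem:small} gives $E_c>0$. By Proposition \ref{prop:lwp}, Theorem \ref{thm:N} amounts to $E_c=\infty$. In Sections 3--5 we assume that $E_c<\infty$.

The symmetries we use are $(g_{\la,y}h)(x):=\la^{\frac{d-2}2}h(\la x+y)$. They tend weakly to $0$ as $|\log\la|+|y|\to\infty$.

\subsection{Construction of a minimal blow-up solution}
The argument is the usual one \cite{KM,KV}. We give it to show that gauge invariance plays no role.

\begin{prop}\label{prop:PS}
Let $u_n$ be maximal solutions with $\limsup E(u_n)\le E_c$, such that $S_{\{t\ge0\}}(u_n)\to\infty$ and $S_{\{t\le0\}}(u_n)\to\infty$. Then, after applying symmetries, a subsequence of $h_n:=u_n(0)$ converges in $\dot H^1$.
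\end{prop}

\begin{proof}
By Lemma \ref{lem:small} and \eqref{GMO}, there are $s_n,N_n,y_n$ such that
\[
|P_{N_n}e^{is_n\Delta}h_n(y_n)|\gtrsim N_n^{\frac{d-2}2}.
\]
In the radial case $N_n|y_n|$ is bounded, by the radial Sobolev inequality. We apply symmetries and pass to a subsequence, so that $e^{is_n\Delta}h_n\wto\phi\ne0$. We may assume that $s_n\equiv0$ or $s_n\to\pm\infty$. Put $r_n:=h_n-e^{-is_n\Delta}\phi$.

Suppose first that $r_n\to0$ along a subsequence. If $s_n\to\pm\infty$, then $\sup_{\mp t\ge0}\|e^{it\Delta}h_n\|_{2^*}\to0$, and Lemma \ref{lem:small} contradicts the hypothesis. So $s_n\equiv0$, and we are done.

It remains to rule out $\liminf\|\nabla r_n\|_2>0$. Let $a$ be the maximal solution with $a(-s_n)-e^{-is_n\Delta}\phi\to0$. Let $b_n$ be the maximal solution with $b_n(-s_n)=r_n$. We have
\[
E(h_n)=E(a)+E(r_n)+o(1).
\]
This follows from the Brezis--Lieb lemma if $s_n\equiv0$, and from $\|e^{-is_n\Delta}\phi\|_{2^*}\to0$ otherwise. Hence $E(a)<E_c$ and $\limsup E(b_n)<E_c$. Thus $a$ and $b_n$ are global, with gradients bounded in $X(\R)$.

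By \eqref{smooth1} and the Aubin--Lions lemma, along a subsequence $b_n\to b$ and $\nabla b_n\to\nabla b$ in $L^2_{\rm loc}(\R\times\R^d)$. Moreover $\nabla b\in X(\R)$. The linear part $e^{i(t+s_n)\Delta}r_n$ of $b_n$ tends weakly to $0$. Testing the Duhamel formula and using the Strichartz estimates, we obtain
\[
b(t)=-i\int_{-s_\infty}^te^{i(t-s)\Delta}f(b(s))\,ds,\qquad s_\infty:=\lim s_n .
\]
By \eqref{holder}, $\|b\|_W\lec\|b\|_{L^{2p}_{t,x}}^{p-1}\|b\|_W$ on intervals with endpoint $-s_\infty$. So $b$ vanishes near that endpoint, and hence everywhere.

Let $e_n:=f(a)+f(b_n)-f(a+b_n)$. By \eqref{F},
\[
|\nabla e_n|\lec\big(|b_n|^\alpha|\nabla a|+|a|^\alpha|\nabla b_n|\big)(|a|+|b_n|)^{p-1-\alpha}.
\]
To estimate this in $L^2_tL^{2_*}_x$, we may by \eqref{holder} replace the factors $\nabla a$ and $|a|^\alpha$ by bounded functions of compact support. On a compact set, interpolation shows that $b_n\to0$ in $L^q_{t,x}$ for $q<2p$. Likewise $\nabla b_n\to0$ in $L^{q_1}_tL^{q_2}_x$ for $q_1<2p$ and $q_2<\kappa$. After the replacement, H\"older's inequality requires only such exponents. Hence $\|\nabla e_n\|_{L^2_tL^{2_*}_x}\to0$.

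Theorem \ref{thm:stab} with $\tilde u=a+b_n$ and $t_0=-s_n$ now bounds $S_\R(u_n)$, a contradiction.
\end{proof}

\begin{defn}\label{def:ap}
A nonzero maximal solution $u$ on $I$ is \emph{almost periodic} if there are $t_k\in I$, $\la_k>0$ and $x_k\in\R^d$ ($k\in\Z$) with the following properties. The intervals $J_k=[t_k,t_{k+1})$ partition $I$, and
\[
|J_k|\sim\la_k^2,\qquad\la_{k+1}\sim\la_k,\qquad|x_{k+1}-x_k|\lec\la_k,\qquad S_{J_k}(u)\lec1 .
\]
Moreover, with $(\la(t),x(t)):=(\la_k,x_k)$ on $J_k$, the set $\{g_{\la(t),x(t)}u(t):t\in I\}$ is precompact in $\dot H^1$. In the radial case $x_k=0$.
\end{defn}

The closure of this set does not contain $0$, by energy conservation. Note also that $\la(t)\to0$ at any finite endpoint of $I$.

\begin{thm}\label{thm:ap}
There exists an almost periodic solution.
\end{thm}

\begin{proof}
By the definition of $E_c$, after time translations there is a sequence as in Proposition \ref{prop:PS}. Let $u$ be the maximal solution with the limiting data. Then $E(u)\le E_c$, and by Theorem \ref{thm:stab} its norm $S$ is infinite in both time directions. Proposition \ref{prop:PS} applied to time translates of $u$ shows that its orbit is precompact modulo symmetries.

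Hence there are finitely many $\phi_j\ne0$ and symmetries $g(t)=g_{\la(t),x(t)}$ such that each $g(t)u(t)$ lies within $\frac12\|\nabla\phi_j\|_2$ of some $\phi_j$. No sequence of such functions tends weakly to $0$. Therefore $K:=\{g(t)u(t)\}$ is precompact.

By Theorem \ref{thm:stab}, there is $\tau>0$ such that the solutions with data in $\overline K$ exist on $[-\tau,\tau]$ and satisfy $S\le1$ there. Their values form a compact subset of $\dot H^1\setminus\{0\}$. Consequently $|t'-t|\le\tau\la(t)^2$ implies
\[
t'\in I,\qquad\la(t')\sim\la(t),\qquad|x(t')-x(t)|\lec\la(t).
\]
We obtain the $t_k$ by starting at $t_0=0$ and taking steps of length $\tau\la(t_k)^2$ in both directions. These times cannot accumulate inside $I$.
\end{proof}

\subsection{Further refinements}
Given integers $k_n$, shift the index by $k_n$. Then translate and rescale $u$ so that $(t_0,\la_0,x_0)=(0,1,0)$. Along a subsequence, the data at $t=0$ converge in $\dot H^1$, and the parameters converge for each $k$. By Theorem \ref{thm:stab}, the limit is an almost periodic solution with the limiting parameters. We call it a \emph{limit along $k_n$}.

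Time reversal $u\mapsto\bar u(-t)$ replaces $F(z)$ by $F(\bar z)$ and preserves \eqref{F}. We use it freely.

\begin{prop}\label{prop:two}
There is an almost periodic solution of one of the following types:
\begin{itemize}
\item $I=(0,\infty)$, $\la(t)\sim\sqrt t$ and $|x(t)|\lec\sqrt t$ \ (self-similar scenario);
\item $\la(t)\le1$ on $I$ \ (bounded scale scenario).
\end{itemize}
\end{prop}

\begin{proof}
Suppose that for every $n$ there is $k_n$ with $\la_j\le2\la_{k_n}$ whenever $|j-k_n|\le n$. Then a limit along $k_n$ is, after rescaling, of the second type.

Otherwise there is $L$ such that for each $k$ some $j$ with $|j-k|\le L$ has $\la_j>2\la_k$. Starting from $k_0=0$, we obtain $k_m$ with $|k_{m+1}-k_m|\le L$ and $\la_{k_{m+1}}>2\la_{k_m}$. The $k_m$ are distinct, so they tend to $+\infty$ or to $-\infty$. By time reversal we assume the former.

For $i\ge0$ let $m(i)$ be the first $m$ with $k_m\ge i$. Then $\la_i\sim\la_{k_{m(i)}}$, and $m(j)-m(i)\ge(j-i)/L-1$ for $j\ge i$. Therefore
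\[
\la_j\gtrsim2^{(j-i)/L}\la_i\qquad(j\ge i\ge0).
\]
For a limit along $k_n=n$, this holds for all integers $i\le j$. Summing geometric series, we find $t_k-\inf I\sim\la_k^2$ and $\sup I=\infty$. We also find that $x_k$ has a limit $x_{-\infty}$ as $k\to-\infty$, with $|x_k-x_{-\infty}|\lec\la_k$. A translation gives the first type.
\end{proof}

\section{Unique continuation: Self-similar scenario}

Fix a smooth $\varphi:\R\to\R$ with $\varphi(0)=0$ and $\varphi'$ nonincreasing, such that $\varphi'=1$ on $(-\infty,1]$ and $\varphi'=0$ on $[2,\infty)$. The function $\varphi_\Lambda(y_1):=\Lambda\varphi(y_1/\Lambda)$ is nondecreasing and bounded above. It is at most $y_1$, with equality for $y_1\le\Lambda$. We use the following case of \cite[Theorem 2.1]{IK}.

\begin{thm}[Ionescu--Kenig]\label{thm:IK}
Let $d\ge3$. There is $\bar C=\bar C(d)$ with the following property. Let $z\in C([0,1];L^2)$ satisfy $z(0)=z(1)=0$ and $(i\p_s+\Delta)z\in L^2_sL^{2_*}_y$. Then for all $\beta\ge0$ and $\Lambda\ge\Lambda_0(\beta)$,
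\[
\|e^{\beta\varphi_\Lambda(y_1)}z\|_{L^2_sL^{2^*}_y}\le\bar C\,\|e^{\beta\varphi_\Lambda(y_1)}(i\p_s+\Delta)z\|_{L^2_sL^{2_*}_y}.
\]
\end{thm}

\begin{lem}\label{lem:half}
Let $z\in C([0,1];L^2)\cap L^2_sL^{2^*}_y$ satisfy $z(0)=z(1)=0$ and $|(i\p_s+\Delta)z|\le V|z|$, where $V\in L^\infty_sL^{d/2}_y$. Assume that, for every $b>0$,
\begin{equation}\label{Vcond}
\lim_{R\to\infty}\sup_s\|V(s)\|_{L^{d/2}(y_1>R)}=0,\qquad
\lim_{\sigma\to0}\sup_s\|V(s)\|_{L^{d/2}(|y_1-b|<\sigma)}=0 .
\end{equation}
Then $z=0$ for $y_1>0$.
\end{lem}

\begin{proof}
Suppose that the restriction of $V$ to $\{y_1>b,\ z\ne0\}$ has norm at most $1/(2\bar C)$ in $L^\infty_sL^{d/2}_y$. Theorem \ref{thm:IK} and H\"older's inequality give
\[
\|e^{\beta\varphi_\Lambda}z\|_{L^2_sL^{2^*}_y}\le\tfrac12\|e^{\beta\varphi_\Lambda}z\|_{L^2_sL^{2^*}_y}+\bar Ce^{\beta b}\|V\|_{L^\infty_sL^{d/2}_y}\|z\|_{L^2_sL^{2^*}_y}.
\]
The left side is finite, so the first term on the right can be absorbed. Given $b'>b$, choose $\Lambda\ge\max\{b',\Lambda_0(\beta)\}$. Then $\|z\|_{L^2_sL^{2^*}(y_1>b')}\lec e^{-\beta(b'-b)}$. Letting $\beta\to\infty$, we find that $z=0$ for $y_1>b$.

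By the first condition in \eqref{Vcond}, this applies to large $b$. Let $b_*$ be the infimum of those $b>0$ for which $z=0$ on $\{y_1>b\}$. If $b_*>0$, the second condition allows us to take $b=b_*-\sigma$ with a small $\sigma>0$. This is a contradiction.
\end{proof}

\begin{thm}\label{thm:ss}
The self-similar scenario does not occur.
\end{thm}

\begin{proof}
In this scenario the family $\{t^{\frac{d-2}4}u(t,\sqrt t\,\cdot):t>0\}$ is precompact in $\dot H^1$. In particular $u(t)\wto0$ as $t\downarrow0$, so that
\[
u(t)=-i\int_0^te^{i(t-s)\Delta}f(u(s))\,ds .
\]
Since $f(u)\in L^\infty_tL^{2_*}_x$, the Strichartz estimate gives $u\in C((0,\infty);L^2)$ and $\|u(t)\|_2\lec\sqrt t$. Set $u(t)=0$ for $t\le0$. Then $u\in C(\R;L^2)$ satisfies the equation on all of $\R$ in the sense of distributions.

Define $D(t):=u(t+1)-u(t)$. Then $D(-1)=0$, and
\begin{equation}\label{Deq}
|(i\p_t+\Delta)D|\le Q|D|,\qquad Q(t):=C\big(|u(t)|^{p-1}+|u(t+1)|^{p-1}\big).
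\end{equation}
For $t>0$ we can write
\begin{equation}\label{G}
|u(t,x)|^{p-1}=t^{-1}G_t(x/\sqrt t),\qquad\{G_t\}_{t>0}\text{ precompact in }L^{d/2}.
\end{equation}

\emph{Step 1: $\|D(t)\|_2\to0$ as $t\to\infty$.} We have
\[
D(t)=(e^{i\Delta}-1)u(t)-i\int_t^{t+1}e^{i(t+1-s)\Delta}f(u(s))\,ds .
\]
The first term is bounded in $L^2$ by $\|\min\{|\xi|,1\}\,|\xi|\hat u(t)\|_2$, which tends to $0$ by precompactness. Precompactness also lets us write, for any $\e>0$,
\[
f(u(s))=f_1(s)+f_2(s),\qquad\|f_1(s)\|_{2_*}\le\e,\qquad\|f_2(s)\|_2\le C_\e s^{-1/2}.
\]
By the Strichartz estimate, the second term is $O(\e+C_\e t^{-1/2})$.

\emph{Step 2: $D\in L^2([-1,\infty);L^{2^*})$.} Since $D\in L^\infty_tL^{2^*}_x$, only large times matter. By \eqref{G}, for any $\e>0$ there is $K$ such that, for $t\ge1$,
\[
Q\le Q_1+Kt^{-1}\mathbf 1_{\{|x|\le K\sqrt t\}},\qquad\|Q_1(t)\|_{d/2}\le\e .
\]
We apply the Strichartz estimate to \eqref{Deq} on $[1,T']$. With $\e$ fixed and small, the term containing $Q_1$ is absorbed. We obtain, uniformly in $T'$,
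\begin{equation}\label{Dstr}
\|D\|_{X([1,T'])}\lec\|D(1)\|_2+\sum_{T=1,2,4,\dots}\frac KT\int_T^{2T}\|D(t)\|_{L^2(|x|\le2K\sqrt T)}\,dt .
\end{equation}
The solutions $u^T(t,x):=T^{\frac{d-2}4}u(Tt,\sqrt Tx)$ have gradients bounded in $X([1,3])$, because $[T,3T]$ meets a bounded number of the $J_k$. By \eqref{smooth2} with $\sigma=1/T$, the term with index $T$ in \eqref{Dstr} equals
\[
K\sqrt T\int_1^2\|u^T(t+T^{-1})-u^T(t)\|_{L^2(|x|\le2K)}\,dt\lec_KT^{\frac12-\frac34}.
\]
Hence the sum converges.

\emph{Step 3: pseudo-conformal transformation.} For $0<s\le1$ set
\[
z(s,y):=s^{-d/2}e^{i|y|^2/4s}\,\overline{D(s^{-1}-2,\ y/s)},\qquad V(s,y):=s^{-2}Q(s^{-1}-2,\ y/s),
\]
and set $z(0):=0$. The transformation preserves the $L^2_x$ and $L^2_tL^{2^*}_x$ norms. By Steps 1 and 2, $z\in C([0,1];L^2)\cap L^2_sL^{2^*}_y$. Moreover $z(1)=0$ and $|(i\p_s+\Delta)z|\le V|z|$.

By \eqref{G}, $V(s)$ is a sum of at most two functions $C\mu^{-2}G_t(y/\mu)$. Here $0<t\le1/s$ and $\mu=s\sqrt t\le1$. Thus $V\in L^\infty_sL^{d/2}_y$, and the first condition in \eqref{Vcond} holds.

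For the second condition, let $\sigma<b/2$. The norm of $\mu^{-2}G_t(\cdot/\mu)$ on $\{|y_1-b|<\sigma\}$ is the norm of $G_t$ on the slab $\{|x_1-b/\mu|<\sigma/\mu\}$. If $\mu\le\sqrt\sigma$, this slab lies in $\{x_1>b/(2\sqrt\sigma)\}$. Otherwise its width is at most $2\sqrt\sigma$. In both cases the norm tends to $0$ with $\sigma$, uniformly on the precompact family $\{G_t\}$.

Lemma \ref{lem:half} and its reflection in $y_1$ give $z=0$. So $u(t+1)=u(t)$ for all $t\ge-1$. Since $u=0$ for $t\le0$, it follows that $u\equiv0$, a contradiction.
\end{proof}

\section{Virial argument: Bounded scale scenario}

In this section $u$ is almost periodic with $\la(t)\le1$. We show that this is impossible, which completes the proof of Theorem \ref{thm:N}.

\subsection{Radial case}
Take $Y=x\chi(x/R)$ in \eqref{mom}, where $\chi=1$ on $\{|x|\le1\}$ and $\chi=0$ on $\{|x|\ge2\}$. Since $F\ge0$,
\[
Z_Y'\ge4\|\nabla u\|_2^2-C\int_{|x|\ge R}\Big(|\nabla u|^2+\frac{|u|^2}{|x|^2}+|u|^{2^*}\Big)dx .
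\]
By precompactness and $\la\le1$, we can fix $R$ so that $Z_Y'\ge c>0$ on $I$. On the other hand,
\[
|Z_Y(t)|\lec R\|u(t)\|_{L^2(|x|\le2R)}\lec R^2 .
\]
Therefore $I$ is bounded, and $\la(t)\to0$ at both endpoints. Then $u(t)\wto0$ in $\dot H^1$, and so $Z_Y(t)\to0$, at both endpoints. This contradicts $Z_Y'>0$.

\subsection{Non-radial case}\label{sec:nonrad}
Let $d\ge5$. We have $e^{-it\Delta}u(t)\wto0$ as $t$ approaches either endpoint of $I$. At a finite endpoint this holds because $\la(t)\to0$. At an infinite endpoint it follows from $|t|/\la(t)^2\to\infty$, precompactness, and dispersion. Hence, as weak limits,
\begin{equation}\label{red}
u(t)=i\int_t^{\sup I}e^{i(t-s)\Delta}f(u(s))\,ds=-i\int_{\inf I}^te^{i(t-s)\Delta}f(u(s))\,ds .
\end{equation}

\begin{prop}\label{prop:L2}
There is $\sigma>0$ such that $\sup_t\|u_N(t)\|_2\lec N^\sigma$. Consequently $u\in C(I;H^1)$, and the set $\{u(t,\cdot+x(t)):t\in I\}$ is precompact in $L^2$. Moreover $\|u(t)\|_2\to0$ at any finite endpoint of $I$.
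\end{prop}

\begin{proof}
Put $a(N):=\sup_ta_{u(t)}(N)$. This is bounded. It tends to $0$ as $N\to0$, by Bernstein's inequality, precompactness, and $\la\le1$. From \eqref{red}, \eqref{kernel}, and Lemma \ref{lem:K},
\[
N^{-\de}\sup_t\|u_N(t)\|_r\lec\sum_{j\ge0}2^{-j\de}a(2^jN)^{1+c_0}.
\]
The right side is nondecreasing in $N$, so it also bounds $a(N)$. Given $\e>0$, we can therefore choose $N_0$ so that
\[
a(N)\le\e\sum_{N\le M\le N_0}(N/M)^\de a(M)+C_\e N^\de\qquad(N\le N_0).
\]
Multiply by $N^{-\de/2}$ and take the maximum over $N_1\le N\le N_0$. For small $\e$ the sum is absorbed. Letting $N_1\to0$, we obtain $a(N)\lec N^{\de/2}$.

Let $\frac1q=\frac{1-\vartheta}2+\frac\vartheta r$. Interpolation with $\|u_N\|_2\lec N^{-1}$ gives
\[
\|u_N(t)\|_q\lec\min\{N^{-1+\vartheta(1+\frac32\de)},\ N^{-1+\vartheta(1+\de)}\}.
\]
This is summable in $N$ when $\vartheta$ is slightly less than $\frac1{1+\de}$, that is, when $q$ is slightly less than $2^*$. So $u\in L^\infty_tL^q_x$ for such $q$.

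Since $d\ge5$, we can choose such a $q$ with
\[
\gamma:=\frac{(p-1)d}q\in\Big(2,\frac d2\Big),\qquad\mu:=\gamma-2\notin\mathbb Q .
\]
Define $\rho\in(2,\infty)$ by $\frac1{\rho'}=\frac12+\frac{p-1}q$, so that $\frac d2-\frac d\rho=\gamma$. Pairing the two formulas in \eqref{red}, we get
\[
\|u_N(t)\|_2^2\lec\int_0^\infty\!\!\int_0^\infty\min\{N^{2\gamma},(s+s')^{-\gamma}\}\,ds\,ds'\ \sup_s\|P_Nf(u(s))\|_{\rho'}^2\lec N^{2\mu}\sup_s\|P_Nf(u(s))\|_{\rho'}^2 .
\]

Suppose that $\|u(t,\cdot+y)-u(t)\|_2\lec|y|^\nu$ for all $t,y$ and some $\nu\in(0,1]$. This is true for $\nu=1$. By H\"older's inequality, $f(u)$ satisfies the same bound in $L^{\rho'}$. Hence $\|P_Nf(u)\|_{\rho'}\lec N^{-\nu}$, and $\|u_N\|_2\lec N^{\mu-\nu}$ for all $N$. If $\nu>\mu$, this gives the supposition with $\nu-\mu$ in place of $\nu$. After finitely many steps $\nu<\mu$, and the first claim follows.

In particular, the low frequencies of $u(t)$ are uniformly small in $L^2$. For fixed $N$, the set $\{u_{>N}(t,\cdot+x(t))\}$ is precompact in $L^2$ because $\la\le1$. Also $\|u_{>N}(t)\|_2\to0$ when $\la(t)\to0$. The remaining claims follow.
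\end{proof}

By \eqref{mom} with constant $Y$, the momentum $P:=\Im\int\bar u\nabla u\,dx$ is conserved. After a rotation, $P$ is parallel to the $x_d$-axis. Write $x=(x',x_d)$ and take $Y=\nabla\LR{x'}$. The function $\LR{x'}$ is convex, and with $n=d-1\ge3$,
\begin{equation}\label{bilap}
-\Delta^2\LR{x'}=\frac{(n-1)(n-3)}{\LR{x'}^3}+\frac{6(n-3)}{\LR{x'}^5}+\frac{15}{\LR{x'}^7}.
\end{equation}
Thus $Z_Y$ is bounded, and
\begin{equation}\label{Zinc}
Z_Y'(t)\ge15\int\LR{x'}^{-7}|u(t,x)|^2\,dx>0 .
\end{equation}
To reach a contradiction, it suffices to show that $Z_Y\to0$ along a sequence approaching each endpoint of $I$. At a finite endpoint this follows from $\|u(t)\|_2\to0$.

At an infinite endpoint, choose times $s_n$ approaching it along which the integral in \eqref{Zinc} tends to $0$. We may assume that $u(s_n,\cdot+x(s_n))\to h$ in $L^2$. If $h=0$, then $Z_Y(s_n)\to0$.

If $h\ne0$, then necessarily $|x'(s_n)|\to\infty$. Along a subsequence, $Y(\cdot+x(s_n))$ converges pointwise and boundedly to a constant vector $\omega$ with $\omega_d=0$. Hence
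\[
|Z_Y(s_n)|=|Z_Y(s_n)-2\omega\cdot P|\le2\|(Y-\omega)u(s_n)\|_2\|\nabla u(s_n)\|_2\to0 .
\]
Theorem \ref{thm:N} is proved.

\section{The Boussinesq equation}

From now on $F(z)=\frac1{p+1}|\Re z|^{p+1}$. We consider solutions $v$ of \eqref{v} with energy at most a fixed number $\E_0$, and constants may depend on $\E_0$. The function $\psi=\Re v+iU^{-1}\Im v$ solves \eqref{psi}, and $\|\nabla\psi\|_X\sim\|\LR\nabla v\|_X$.

\subsection{Global existence}

\begin{prop}\label{prop:gwp}
Every such solution is global, and $\sup_{t\in\R}\|\LR\nabla v\|_{X([t,t+1])}\lec1$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:N}, solutions of \eqref{NLS} with energy at most $\E_0$ satisfy $\|u\|_{L^{2p}_{t,x}}\le L_0$ for some $L_0$. Suppose that $J=[t_0,t_1]$ lies in the lifespan of $v$, that $|J|\le\tau\le1$, and that $\|\psi\|_{L^{2p}(J\times\R^d)}=L_0+1$. Then $\|\nabla\psi\|_{X(J)}\lec1$ by Proposition \ref{prop:lwp}. Put
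\[
\zeta(t):=-i\int_{t_0}^te^{i(t-s)\Delta}\Re\psi(s)\,ds,\qquad\text{so that}\qquad\|\nabla\zeta\|_{X(J)}\lec\tau .
\]
The function $\psi-\zeta$ solves \eqref{NLS} up to the error $e=f(\psi)-f(\psi-\zeta)$. By \eqref{F} and \eqref{holder}, $\|\nabla e\|_{L^2_tL^{2_*}_x}\lec\tau^\alpha$.

Let $u$ solve \eqref{NLS} with $u(t_0)=\psi(t_0)$; its energy is at most $\E_0$. If $\tau=\tau(\E_0)$ is small, Theorem \ref{thm:stab} gives $\|u-\psi\|_{L^{2p}(J\times\R^d)}<1$, a contradiction. So $\|\psi\|_{L^{2p}_{t,x}}\le L_0+1$ on every subinterval of the lifespan of length at most $\tau$. Proposition \ref{prop:lwp} completes the proof.
\end{proof}

\subsection{Scattering}
By time reversal it suffices to consider $t\to+\infty$. We need a Morawetz estimate and a scattering criterion.

\begin{lem}\label{lem:mor}
We have $\displaystyle\int_\R\int\frac{F(v)}{\LR x}\,dx\,dt\lec1$.
\end{lem}

\begin{proof}
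Apply \eqref{mom} to $\psi=w+i\phi$ with $Y=\chi(x/R)\nabla\LR x$. Since $|\dv Y|\lec\LR x^{-1}$, Hardy's inequality gives
\[
|Z_Y|=\Big|4\int w\,Y\cdot\nabla\phi+2\int(\dv Y)w\phi\Big|\lec\|w\|_2\|\nabla\phi\|_2\lec1 .
\]
The terms of \eqref{mom} in which a derivative falls on $\chi$ are $O(1/R)$. The others are nonnegative, by convexity and \eqref{bilap} with $n=d$. Moreover $\Delta\LR x\ge(d-1)/\LR x$. Integrate over a bounded time interval and let $R\to\infty$.
\end{proof}

Recall that $\ell=pr'\in(2,2^*)$. For any time interval $J$ at distance at least $\tau$ from $t$, the dispersive estimate gives
\begin{equation}\label{tail}
\Big\|\int_Je^{-i(t-s)H}Uf(v(s))\,ds\Big\|_r\lec\tau^{-\de}\sup_{s\in J}\|v(s)\|_\ell^p .
\end{equation}

\begin{lem}\label{lem:crit}
There is $\e>0$ such that $v$ scatters forward whenever, for some $T\in\R$ and $L\ge1$,
\[
\sup_{\tau\ge L}\|e^{-i\tau H}v(T)\|_{2^*}\le\e,\qquad\sup_{T\le t\le T+L+1}\|v(t)\|_\ell\le\e .
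\]
\end{lem}

\begin{proof}
Divide $[T+L,T+L+1]$ into $m$ equal intervals. By Proposition \ref{prop:gwp}, one of them, say $[T_1,T_2]$, satisfies $S_{[T_1,T_2]}(v)\lec1/m$. For $t\ge T_2$ write
\[
e^{-i(t-T_2)H}v(T_2)=e^{-i(t-T)H}v(T)+D_1(t)+D_2(t),
\]
where $D_1$ and $D_2$ are the Duhamel integrals over $[T,T_1]$ and $[T_1,T_2]$.

By \eqref{holder}, $\|\nabla D_2\|_2\lec m^{-\frac{p-1}{2p}}$. By \eqref{tail}, $\|D_1\|_r\lec m^\de\e^p$. Also $\|D_1\|_2\le\|v(T)\|_2+\|v(T_1)\|_2\lec1$, and $2<2^*<r$. Choosing $m$ large and then $\e$ small, we make all three terms small in $L^{2^*}$. Lemma \ref{lem:small} gives $S_{[T_2,\infty)}(v)<\infty$.
\end{proof}

We record two compactness facts.

First, by Proposition \ref{prop:gwp} and the Arzel\`a--Ascoli theorem, any sequence of solutions has a subsequence that converges weakly in $H^1$, locally uniformly in time. The convergence is strong in $L^2_{\rm loc}$. The limit satisfies the Duhamel formula and has locally finite Strichartz norms, so it is a solution. The energy is lower semicontinuous under this convergence.

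Second, by Lions' vanishing lemma there are $R_0,\e_1>0$ such that
\begin{equation}\label{bubble}
\|v(t)\|_\ell>\e\quad\Longrightarrow\quad\|v(t)\|_{L^2(|x-y|\le R_0)}\ge\e_1\ \text{ for some }y .
\end{equation}
In the radial case such $y$ are bounded, so we can take $y=0$ after enlarging $R_0$. When the conclusion of \eqref{bubble} holds, we say that $v$ \emph{concentrates at} $(t,y)$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Suppose that some solution $v$ does not scatter forward. Let $\N$ be the set of nonzero solutions $\tilde v$ with energy at most $\E_0$ such that
\begin{equation}\label{N}
\|e^{-i\tau H}\tilde v(t)\|_r\le C_0|\tau|^{-\de}\qquad(t\in\R,\ \tau\ne0).
\end{equation}
Here $C_0=C_0(\E_0)$ is a bound for $\tau^\de$ times the left side of \eqref{tail}. Condition \eqref{N} is preserved by translations and weak limits.

\emph{Step 1: $\N\ne\emptyset$.} By \eqref{tail}, $e^{itH}v(t)$ has weak limits $v_\pm\in H^1$ as $t\to\pm\infty$, and
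\begin{equation}\label{Nv}
\|e^{-i\tau H}v(t)-e^{-i(t+\tau)H}v_\mp\|_r\le C_0|\tau|^{-\de}\qquad(\pm\tau>0).
\end{equation}
We have $\|e^{-itH}v_\pm\|_{2^*}\to0$ as $t\to\infty$. Interpolate \eqref{Nv} with the $L^2$ bound. We find $L=L(\E_0)$ such that the first hypothesis of Lemma \ref{lem:crit} holds for all large $T$. The second hypothesis must then fail, so $v$ concentrates at points $(t_n,y_n)$ with $t_n\to\infty$.

Any weak limit of $v(t_n+\cdot,y_n+\cdot)$ is nonzero. It satisfies \eqref{N}, because the linear terms in \eqref{Nv} tend to $0$.

\emph{Step 2: a minimal element.} No $\tilde v\in\N$ scatters forward. Otherwise \eqref{N} would force its scattering state, and hence its energy, to vanish. By \eqref{N}, the first hypothesis of Lemma \ref{lem:crit} holds for $\tilde v$ and every $T$. So $\tilde v$ concentrates at some time in every interval of length $L+1$.

Take a sequence in $\N$ whose energies tend to $\E_*:=\inf_\N\E$. Translate each term so that it concentrates at $(0,0)$. A weak limit $v_*$ belongs to $\N$ and has energy $\E_*$.

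\emph{Step 3: contradiction.} Choose points of concentration $(t_k,y_k)$ of $v_*$, $k\ge1$, with $1\le t_{k+1}-t_k\le3(L+1)$. Put $v_k:=v_*(t_k+\cdot,y_k+\cdot)$. Any weak limit $v_\infty$ of a subsequence belongs to $\N$, so its energy equals $\E_*$. Both terms of the energy in \eqref{v} are weakly lower semicontinuous. Along that subsequence, therefore,
\[
v_k(\tau_k)\to v_\infty(\tau)\quad\text{strongly in }H^1\qquad\text{whenever }\tau_k\to\tau .
\]
Thus the set $\{v_k(t_{k+1}-t_k)\}_k$ is precompact in $L^2$. Its $k$-th element has $L^2$ norm at least $\e_1$ on the ball of radius $R_0$ about $y_{k+1}-y_k$. It follows that $|y_{k+1}-y_k|\lec1$, and so $\LR{y_k}\lec k$.

Next, there are $R,c>0$ such that, for all large $k$,
\[
\int_0^1\int_{|x|\le R}F(v_k)\,dx\,dt\ge c .
\]
If not, Fatou's lemma gives a limit $v_\infty\in\N$ with $\Re v_\infty=0$ on $[0,1]\times\R^d$. Then $\Im v_\infty=H^{-1}\p_t\Re v_\infty=0$ there as well, which is impossible.

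We conclude that
\[
\int_\R\int\frac{F(v_*)}{\LR x}\,dx\,dt\gtrsim\sum_k\frac1k=\infty ,
\]
contradicting Lemma \ref{lem:mor}.

So every solution scatters. Lemma \ref{lem:small}, applied at large $|T|$, then gives $S_\R(v)<\infty$. Since $w=\Re v$, the proof is complete.
\end{proof}

\end{document}
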